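\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{dfn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\mC}{\mathbb{C}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\bz}{{\bf z}}
\newcommand{\calA}{{\cal A}}
\newcommand{\calB}{{\cal B}}
\newcommand{\calC}{{\cal C}}
\newcommand{\calE}{{\cal E}}
\newcommand{\calG}{{\cal G}}
\newcommand{\calI}{{\cal I}}
\newcommand{\calO}{{\cal O}}
\newcommand{\calS}{{\cal S}}
\newcommand{\calU}{{\cal U}}
\newcommand{\calW}{{\cal W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\qed}{\hfill\rule{1ex}{1ex}\par\medskip}

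\begin{document}

\title{Stable divergence of the Birkhoff normalization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study real-analytic Hamiltonian systems with $n\ge3$ degrees of freedom near a nonresonant elliptic singular point. We prove that the Hamiltonians with a convergent normalization are nowhere dense among the Hamiltonians which are bounded and holomorphic in a given polydisk. This holds for every polydisk and every nonresonant frequency vector. We also construct Hamiltonians which are not limits of locally integrable ones in any complex neighborhood of the singular point. Thus the conjecture that locally integrable Hamiltonians are dense fails for $n\ge3$. The proof continues a resonant family of complex invariant tori from the singular point to a region where the dynamics is governed by a H\'enon map.
\end{abstract}

\section{Introduction}

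In the complex notation of \cite{Tre}, a Hamiltonian system near an elliptic singular point reads
\begin{equation}
\label{sys}
 \dot z=i\partial_{\overline z}H,\quad \dot{\overline z}=-i\partial_zH,\qquad
 H=\sum_{j=1}^n\omega_j\kappa_j+O_3(\bz),\quad \kappa_j=z_j\overline z_j .
\end{equation}
The variables $z,\overline z\in\mC^n$ are independent, $\bz=(z,\overline z)$, and $O_m(\bz)$ stands for terms of degree at least $m$. A function is called real if it takes real values when $\overline z$ is the complex conjugate of $z$. The vector $\omega\in\mR^n$ is nonresonant if $\langle k,\omega\rangle\ne0$ for all $k\in\mZ^n\setminus\{0\}$.

For nonresonant $\omega$ a formal canonical change of variables turns $H$ into a power series $N(\kappa)$, the Birkhoff normal form \cite{Birk}. We call $H$ locally integrable if this change can be chosen convergent. By Ito's theorem \cite{Ito} this is equivalent to the existence of $n$ independent commuting analytic integrals near the origin.

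Siegel \cite{Sie} proved that locally integrable Hamiltonians form a set of first Baire category. P\'erez-Marco \cite{PM} showed that this set is also small in the sense of potential theory, and Krikorian \cite{Krik} proved that even the series $N$ is generically divergent. These theorems leave open whether locally integrable Hamiltonians are dense. There is a reason to think that they are. If we stop the normalization at a finite order and discard the remainder, we obtain a locally integrable Hamiltonian with the same jet as $H$. So the obstruction to convergence lies in terms of arbitrarily high degree, and one may hope to remove it by a small change of these terms.

The problem has been raised in several forms. Krikorian \cite[Question 4 and the lines after it]{Krik} asks it for symplectic maps, with uniform approximation on a fixed complex domain. The list of plans in \cite{Tre} ends with the construction of a correction of high order, with a bound on its norm in a polydisk, which makes a given Hamiltonian integrable. Corrections of arbitrarily high order were obtained in \cite{Tre2}, without any claim of smallness. Fayad, Paradela, Saprykina and Seara \cite{FPSS} point out that the conjectured density of locally integrable Hamiltonians, together with their results, would imply an analytic version of Douady's theorem on the density of unstable equilibria.

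We show that for $n\ge3$ the conjecture is false. In Section \ref{sec:basic} we state two results.
\begin{itemize}
\item For any nonresonant $\omega$ and any polydisk, the normalization diverges on an {\it open and dense} set of Hamiltonians (Theorem \ref{theo:dense}).
\item Arbitrarily close to any nondegenerate normal form there is a Hamiltonian which cannot be approximated by locally integrable ones in {\it any} neighborhood of the origin (Theorem \ref{theo:germ}).
\end{itemize}
No arithmetic or convexity assumptions are needed. According to \cite{FPSS}, Krikorian has announced a proof of density; we have not seen its precise statement. Our theorems exclude, for flows with $n\ge3$, any version with uniform approximation on a complex neighborhood. They say nothing about two degrees of freedom or about symplectic maps.

In Section \ref{sec:stable} we reduce both theorems to one quantitative proposition. The rest of the paper proves it. In Section \ref{sec:pert} we choose a double resonance near the origin and place there a small perturbation whose averaged dynamics is close to a H\'enon map.

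In Section \ref{sec:tori} we study two-dimensional invariant tori with complex actions. When the ratio of the two frequencies is not real, the invariance equation is elliptic. It has no small divisors, and its solutions form finite-dimensional analytic sets.

In Section \ref{sec:cont} we show that local integrability gives one of these sets an excess dimension near the origin. By analytic continuation the excess persists up to the double resonance, however small the domain of integrability may be. In Section \ref{sec:trap} we show that this is impossible. The excess would be a curve of periodic points of a H\'enon-like system, while all such points are confined to a bounded region. The confinement does not depend on the period. This is why the obstruction is open.

Some of these ideas have earlier sources. The tori of Section \ref{sec:tori} are elliptic curves, and the resonances we use correspond to torsion of their normal bundles, as in Arnold's work \cite{Arn}. The isolation of periodic points of complex H\'enon maps is classical \cite{FM}. Analytic continuation of real periodic tori with respect to a parameter was used by Arnaud, Massetti and Sorrentino \cite{AMS}.

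\section{Basic construction}
\label{sec:basic}

\subsection{Spaces}

Let $D_\rho=\{\bz:|z_j|<\rho,\ |\overline z_j|<\rho,\ j=1,\ldots,n\}$. We denote by $\calA^\rho$ the Banach space of bounded holomorphic functions on $D_\rho$ with the sup-norm $\|\cdot\|_\rho$. Let $\calE^\rho\subset\calA^\rho$ consist of the real functions of the form (\ref{sys}), and let $\calE_\omega^\rho\subset\calE^\rho$ consist of those with a given $\omega$.

\begin{dfn}
A Hamiltonian $H$ is locally integrable at a singular point $\bz^0$ if there is a germ of a holomorphic canonical map $\Phi:(\mC^{2n},0)\to(\mC^{2n},\bz^0)$ such that $H\circ\Phi$ depends only on $\kappa$.
\end{dfn}

A small real perturbation of a nonresonant Hamiltonian (\ref{sys}) has exactly one singular point close to the origin. The words ``locally integrable'' always refer to this point. Let $\calI^\rho\subset\calE^\rho$ be the set of locally integrable Hamiltonians with nonresonant frequencies.

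Let $N(\kappa)=\langle\omega,\kappa\rangle+O_2(\kappa)$ be real-analytic, with nonresonant $\omega$. On the plane $\Pi=\{\kappa_3=\ldots=\kappa_n=0\}$ we put
$$
 \Omega_j=\partial N/\partial\kappa_j,\qquad f_j=\Omega_j/\Omega_1,\qquad \tau=f_2,\quad \sigma=f_3 .
$$

\begin{dfn}
\label{dfn:nd}
The normal form $N$ is nondegenerate if

(a) $\tau$ and $\sigma$ are coordinates on $\Pi$ near the origin,

(b) in these coordinates $n!\,\partial_\sigma f_j\notin\mZ$ at the origin for $j=4,\ldots,n$.
\end{dfn}

These conditions involve only $\omega$ and the matrix $A=\partial^2N(0)$. Condition (a) says that the matrix with the rows $(\omega_j,A_{j1},A_{j2})$, $j=1,2,3$, is invertible. If it holds, then $\partial_\sigma f_j$ is a nonconstant affine function of $A_{j1},A_{j2}$ for $j\ge4$. Hence the conditions are open, and for each nonresonant $\omega$ they hold for a dense set of matrices $A$.

\subsection{Results}

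\begin{theo}
\label{theo:dense}
Let $n\ge3$ and $\rho>0$.

(a) The set $\calI^\rho$ is nowhere dense in $\calE^\rho$.

(b) For any nonresonant $\omega$ the set $\calI^\rho\cap\calE^\rho_\omega$ is nowhere dense in $\calE^\rho_\omega$. In other words, $\calE^\rho_\omega$ contains an open dense set of Hamiltonians for which every normalizing transformation diverges.
\end{theo}

\begin{theo}
\label{theo:germ}
Let $n\ge3$, and let $N$ be a nondegenerate real-analytic normal form with nonresonant $\omega$. For any $r,\eps>0$ there is a real entire function $G=O_3(\bz)$ with $\|G\|_r<\eps$ such that $H=N+G$ has the following property. For every $\rho>0$ with $H\in\calA^\rho$ there is $\eta(\rho)>0$ such that no real $H'\in\calA^\rho$ with $\|H'-H\|_\rho<\eta(\rho)$ is locally integrable.
\end{theo}

For example, $\omega$ may be Diophantine and $N$ a quadratic polynomial in $\kappa$. The Hamiltonians $H'$ need not have the same frequencies as $H$. Theorem \ref{theo:germ} also restricts the norm bound planned in \cite{Tre}.

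\begin{cor}
Let $H\in\calA^\rho$ be as in Theorem \ref{theo:germ}. Suppose $F_k\in\calA^\rho$ are real, $F_k=O_k(\bz)$, and $H+F_k$ are locally integrable. Then $\|F_k\|_\rho^{1/k}\to\infty$ as $k\to\infty$.
\end{cor}

Indeed, $\eta(\rho')\le\|F_k\|_{\rho'}\le(\rho'/\rho)^k\|F_k\|_\rho$ for any $\rho'<\rho$.

\subsection{The key proposition}

We call a polynomial {\it admissible} if it is real, depends only on $z_j,\overline z_j$ with $j\le3$, is homogeneous of degree $3$ in $z_3,\overline z_3$, and is $O_{50}(\bz)$. Here and below the numerical exponents are chosen for convenience.

\begin{prop}
\label{prop:key}
Let $N$ be as in Theorem \ref{theo:germ}, let $G_0$ be admissible, and let $\rho>0$ be sufficiently small. Then there are an admissible polynomial $g$ and $\lambda_0>0$ with the following property. If $0<\lambda<\lambda_0$ and a real function $H\in\calA^\rho$ satisfies
\begin{equation}
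\label{close}
 \|H-(N+G_0+\lambda g)\|_\rho\le\lambda^{24},
\end{equation}
then $H$ is not locally integrable.
\end{prop}

It is essential that the exponent in (\ref{close}) does not depend on $\rho$.

\section{Divergence is stable}
\label{sec:stable}

In this section we derive the theorems from Proposition \ref{prop:key}.
\smallskip

{\it Proof of Theorem \ref{theo:dense}}. The argument is the same for (a) and (b). Suppose $\calI^\rho$ is dense in a nonempty open subset $\calO$ of $\calE^\rho$ or of $\calE^\rho_\omega$. Adding a quadratic form in $\kappa$ to a Hamiltonian adds the same form to the quadratic part of its normal form. So $\calO$ has a nonempty open subset on which the conditions of Definition \ref{dfn:nd} hold. Take $H_0\in\calI^\rho$ in this subset. Then $H_0\circ\Phi=N(\kappa)$, where $N$ is nondegenerate and $\Phi=\id+O_2(\bz)$ is a real holomorphic canonical map.\footnote{The linear part of $\Phi$ can be removed as in Section \ref{sec:prelim}. If $\Phi$ is not real, its conjugate equals $\Phi\circ\exp h$, where $\exp h$ is the time-one map of a purely imaginary analytic Hamiltonian $h(\kappa)$. Then $\Phi\circ\exp(h/2)$ is real.}

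Choose $\rho_1\le\rho$ such that $\Phi^{-1}$ is holomorphic and bounded in $D_{\rho_1}$, and put $\Lambda=2\rho/\rho_1$. Take $r>0$ so small that
$$
 2r/\rho_1\le\Lambda^{-50},\qquad \Phi(D_r)\subset D_{2r},
$$
and that Proposition \ref{prop:key} applies in $D_r$ with $G_0=0$. It gives a polynomial $g$. The function $f=g\circ\Phi^{-1}$ is real, lies in $\calA^{\rho_1}$ and is $O_{50}(\bz)$. Let $f^{(d)}$ be its Taylor polynomial of degree $d$, and let $\lambda=\Lambda^{-2d}$. The homogeneous part of $f$ of degree $j$ is bounded in $D_t$ by $(t/\rho_1)^j\|f\|_{\rho_1}$. Therefore
$$
 \|\lambda f^{(d)}\|_\rho\le\Lambda^{-d}\|f\|_{\rho_1},\qquad
 \|f-f^{(d)}\|_{2r}\le2\lambda^{25}\|f\|_{\rho_1}.
$$
For large $d$ the first estimate gives $H_0+\lambda f^{(d)}\in\calO$. By the second, any real $H$ with $\|H-H_0-\lambda f^{(d)}\|_\rho<\lambda^{25}$ satisfies $\|H\circ\Phi-N-\lambda g\|_r\le\lambda^{24}$. No such $H$ is locally integrable. This contradicts the density of $\calI^\rho$ in $\calO$. \qed

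{\it Proof of Theorem \ref{theo:germ}}. Take sufficiently small numbers $\rho_j\le1$, $j\ge1$, tending to zero. We define $G_j=\lambda_jg_j$ by induction. The polynomial $g_j$ is given by Proposition \ref{prop:key} for $\rho=\rho_j$ and $G_0=G_1+\ldots+G_{j-1}$. We take $\lambda_j$ below the corresponding threshold and so small that
$$
 \|G_j\|_{r+j}<2^{-j-1}\min\{\eps,\lambda_1^{24},\ldots,\lambda_{j-1}^{24}\}.
$$
Then $G=\sum G_j$ is entire, $\|G\|_r<\eps$, and $\|G-G_1-\ldots-G_j\|_{\rho_j}\le\lambda_j^{24}/2$. For a given $\rho$ take $j$ with $\rho_j<\rho$ and put $\eta(\rho)=\lambda_j^{24}/2$. \qed

\section{The perturbation}
\label{sec:pert}

We begin the proof of Proposition \ref{prop:key} by constructing $g$. The three lemmas of this section are proved in Section \ref{sec:tech}.

\subsection{A double resonance}

Choose an open cone $\calC$ in the real plane $\Pi$ whose closure, apart from the vertex, lies in the open positive quadrant and avoids the kernel of $d\tau(0)$. There is $C_0>0$ such that for small $\kappa\in\calC$
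\begin{equation}
\label{slope}
 |\sigma(\kappa)-\sigma(0)|\le C_0|\tau(\kappa)-\tau(0)| .
\end{equation}

\begin{lem}
\label{lem:div}
There are a complex neighborhood $V\subset\Pi$ of the origin and $\gamma_0>0$ such that at any point of $V$ where $|\im\sigma|\le2C_0|\im\tau|$ we have
$$
 |\langle k,\Omega\rangle|\ge\gamma_0|k|\,|\im\tau|\qquad\mbox{for } k\in\mZ^n,\quad |k_3|+\ldots+|k_n|\le2 .
$$
The same $V$ and $\gamma_0$ serve for all real normal forms sufficiently close to $N$.
\end{lem}

\begin{lem}
\label{lem:res}
Arbitrarily close to the origin there are points $\kappa^*\in\calC$ at which
$$
 \tau=p/q,\qquad \sigma=l/q,\qquad qf_j\notin\mZ\quad(j=4,\ldots,n),
$$
where $p,q,l$ are integers and $\gcd(p,q)=1$.
\end{lem}

We fix such a point $\kappa^*$, so close to the origin that the following conditions hold. We write $|\kappa|=\max|\kappa_j|$.
\begin{itemize}
\item[(i)] $\sqrt{|\kappa^*|}<\rho/20$, and $V$ contains the set $\{\kappa\in\Pi:|\kappa|\le3|\kappa^*|\}$.
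\item[(ii)] For $0<|u|\le2$ the point $\kappa\in\Pi$ with the coordinates $(1-u)(\tau(0),\sigma(0))+u(p/q,l/q)$ satisfies $|\kappa_j/(u\kappa^*_j)-1|<1/4$, $j=1,2$.
\item[(iii)] If $z^a\overline z^{\overline a}$ is a monomial of $G_0$ and $k=a-\overline a$, then $k_1q+k_2p+k_3l\ne0$.
\end{itemize}
Condition (iii) can be met because $k_3$ is odd, so that $\langle k,\omega\rangle\ne0$, and the direction of $(q,p,l)$ is close to that of $\pm(\omega_1,\omega_2,\omega_3)$.

\subsection{Slow and fast angles}

For $j=1,2$ we put $z_j=\sqrt{\kappa_j}\,e^{i\vartheta_j}$, $\overline z_j=\sqrt{\kappa_j}\,e^{-i\vartheta_j}$. Take integers $a_1,a_2$ with $a_1q+a_2p=1$ and introduce the canonical coordinates
\begin{eqnarray*}
&\ph=q\vartheta_2-p\vartheta_1,\qquad \psi=a_1\vartheta_1+a_2\vartheta_2,&\\
&I_\ph=a_1\kappa_2-a_2\kappa_1,\qquad I_\psi=q\kappa_1+p\kappa_2+l\kappa_3,&\\
&x_3=z_3e^{-il\psi},\quad y_3=\overline z_3e^{il\psi},\qquad x_j=z_j,\quad y_j=\overline z_j\quad(j\ge4).&
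\end{eqnarray*}
We write $\theta=(\ph,\psi)$, $I=(I_\ph,I_\psi)$, $Z=(x_j,y_j)_{j\ge3}$. The form
\begin{equation}
\label{form}
 \langle I,d\theta\rangle-i\sum_{j\ge3}y_j\,dx_j
\end{equation}
differs from $-i\sum_{j\ge1}\overline z_j\,dz_j$ by an exact form. The equations of motion are
$$
 \dot\theta=H_I,\quad \dot I=-H_\theta,\quad \dot x_j=iH_{y_j},\quad \dot y_j=-iH_{x_j}.
$$
On $\{Z=0\}$ the frequencies of the normal form in the new coordinates are
$$
 \Omega_\ph=q\Omega_2-p\Omega_1,\quad \Omega_\psi=a_1\Omega_1+a_2\Omega_2,\quad
 \mu_3=\Omega_3-l\Omega_\psi,\quad \mu_j=\Omega_j\ \ (j\ge4).
$$
At $\kappa^*$ we have $\Omega_\ph=\mu_3=0$, $\Omega_\psi=\Omega_1/q$, and $\mu_j/\Omega_\psi\notin\mZ$ for $j\ge4$. Thus $\ph,x_3,y_3$ are slow there and $\psi$ is fast. Since $\omega$ is nonresonant, the number
$$
 b=\mu_3(0)/\Omega_\ph(0)
$$
is irrational.

\subsection{The kick}

The next lemma is the form in which we use the H\'enon map.

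\begin{lem}
\label{lem:henon}
Let $b\in\mR$, $\sin2\pi b\ne0$. There are $B,\eps>0$ and a real trigonometric polynomial $\chi(\ph)$ with the following property. Suppose $a\in\mC$, $|a-b|\le\eps$, and the functions $X,Y\in C^1(\mR,\mC)$ satisfy
$$
 |X'-iaX-\chi\,(X+Y)^2|\le\eps,\qquad |Y'+iaY+\chi\,(X+Y)^2|\le\eps .
$$
If $|X|,|Y|\le B$ on $\mR$, then $|X|,|Y|\le B/2$ on $\mR$.
\end{lem}

The function $\chi(\ph)(x_3+y_3)^3/3$ is a finite combination of terms $e^{ik_1\vartheta_1+ik_2\vartheta_2}z_3^\alpha\overline z_3^{3-\alpha}$. In each term we replace $e^{ik_j\vartheta_j}$ by $(z_j/\sqrt{\kappa_j^*})^{k_j}$ if $k_j\ge0$, and by $(\overline z_j/\sqrt{\kappa_j^*})^{-k_j}$ if $k_j<0$. Then we multiply the sum by $(\kappa_1/\kappa_1^*)^{25}$. The result is the polynomial $g$. It is admissible because $\kappa_1^*,\kappa_2^*>0$.

Put $G=G_0+\lambda g$. Let $G_c(\theta,x_3,y_3)$ be the cubic Taylor term of $G$ with respect to $Z$ at $I=c$. We denote the mean value over $\psi$ by $[\,\cdot\,]$. By (iii), $G_0$ does not contribute to $[G_c]$. So, if $c^*$ is the value of $I$ at $\kappa^*$,
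\begin{equation}
\label{mean}
 [G_c]=\frac\lambda3\,\chi(\ph)(x_3+y_3)^3+\mbox{a cubic form with coefficients }O(\lambda|c-c^*|).
\end{equation}

\section{Complex tori}
\label{sec:tori}

From here to the end of Section \ref{sec:trap}, $H$ satisfies (\ref{close}) and $\lambda$ is small. The constants in $\lesssim$ and $\asymp$ may depend on $N,G_0,\rho,\kappa^*,\chi,B$. They do not depend on $\lambda$, on $H$, or on the parameters $c$ and $m$ introduced below.

\subsection{The wedge}

\begin{lem}
\label{lem:prelim}
After a real canonical change of variables we have
$$
 H=\widetilde N(\kappa)+G+R,\qquad R=O_{50}(\bz),\quad \|R\|_{\rho/2}\lesssim\lambda^{24},
$$
where $\widetilde N-N$ is a real polynomial in $\kappa$ of degree less than $25$ with coefficients $\lesssim\lambda^{24}$. If $H$ is locally integrable, then $H\circ\Phi=\widehat N(\kappa)$ for a holomorphic canonical map $\Phi=\id+O_{49}(\bz)$, and $\widehat N=\widetilde N+O_{50}(\bz)$.
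\end{lem}

This is standard; see Section \ref{sec:prelim}. From now on $\Omega,\mu,\tau,\sigma$ are computed for $\widetilde N$. We put $\widetilde b=\mu_3(0)/\Omega_\ph(0)$, so that $|\widetilde b-b|\lesssim\lambda^{24}$.

Let $T=\{u\in\mC:\ |u|<2,\ \im u>\lambda^7|u|/2\}$. Let $\calG\subset\Pi$ be the set of points with
$$
 (\tau,\sigma)=(1-u)(\tau(0),\sigma(0))+u\,(p/q,l/q)+(0,v),\qquad u\in T,\quad |v|<\lambda\im u .
$$
The values $u=0$ and $u=1$ correspond to the origin and to the double resonance. We identify a point of $\calG$ with the value $c\in\mC^2$ of $I$ at this point, and put
$$
 \delta=\lambda|u| .
$$
By (ii), $|\kappa_j/(u\kappa_j^*)-1|<1/3$ on $\calG$. So $|\kappa_j|\asymp|u|$, and $\sqrt{\kappa_j}$ has a holomorphic branch on $\calG$ which is positive at $\kappa^*$, $j=1,2$. We also have
\begin{equation}
\label{wedge}
 |\im\tau|\asymp\im u\gtrsim\delta^7,\qquad \mu_3-\widetilde b\,\Omega_\ph=\Omega_1v .
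\end{equation}
The second relation holds because $(\mu_3-\widetilde b\,\Omega_\ph)/\Omega_1-\sigma$ is an affine function of $\tau$, while $\mu_3-\widetilde b\,\Omega_\ph$ vanishes at the origin and at $(p/q,l/q)$. By (\ref{slope}) and (i), Lemma \ref{lem:div} applies at all points of $\calG$.

\subsection{Equations}

For an integer $m\ge1$ let $\mT_m=(\mR/2\pi m\mZ)\times(\mR/2\pi\mZ)$, and let $\partial=(\partial_\ph,\partial_\psi)$. Consider a holomorphic graph $I=I(\theta)$, $Z=Z(\theta)$ over a complex neighborhood of $\mT_m$. Suppose that it is invariant, lies in an energy level, and that the form (\ref{form}) is closed on it. Then this form equals $\langle c,d\theta\rangle+dS$, where $S$ is a function on $\mT_m$. Equivalently,
\begin{equation}
\label{P}
 I=c+P,\qquad P=\partial S+i\sum_{j\ge3}y_j\,\partial x_j .
\end{equation}
We write the energy as $\widetilde N(c)+e$. With all frequencies evaluated at $c$, put
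$$
 D=\Omega_\ph\partial_\ph+\Omega_\psi\partial_\psi,\qquad
 W=H-\widetilde N(c)-\Omega_\ph P_\ph-\Omega_\psi P_\psi-\sum_{j\ge3}\mu_jx_jy_j .
$$
Here $W$ is a function of $\theta,I,Z$, with $P=I-c$. The invariance and the energy equation give
\begin{equation}
\label{eq}
\begin{array}{rcl}
 Dx_j-i\mu_jx_j&=&F_j:=iW_{y_j}-\langle W_I,\partial x_j\rangle,\\[1mm]
 Dy_j+i\mu_jy_j&=&F_j^*:=-iW_{x_j}-\langle W_I,\partial y_j\rangle,\\[1mm]
 DS-e&=&F_0:=-W-i\sum_{j\ge3}y_jF_j ,
\end{array}
\end{equation}
where (\ref{P}) is substituted after differentiation of $W$. We regard (\ref{eq}) as an equation
$$
 L_cU=F(c,U),\qquad U=(S,e,Z),
$$
with the parameter $c\in\calG$. The function $S$ is defined up to a constant. We will not need to know that every solution of (\ref{eq}) is an invariant surface.

We use two Banach algebras. The algebra $\calW$ consists of the functions on $\mT_1$ with absolutely convergent Fourier series. Its norm is the sum of the moduli of the coefficients. The algebra $\calB_m$ consists of the functions
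$$
 h=\sum_{k\in\mZ}h_k(\ph)e^{ik\psi},\qquad \|h\|=\sum_k\max|h_k|<\infty,
$$
where the $h_k$ are continuous and $2\pi m$-periodic. The inclusion $\calW\subset\calB_m$ does not increase the norm. In either algebra we put
$$
 \|U\|_1=\|\partial S\|+|e|+\|Z\|+\|\partial Z\|,
$$
and denote the resulting Banach spaces by $\calW^1$ and $\calB_m^1$. By the Arzel\`a--Ascoli theorem the map $U\mapsto Z$ from $\calB^1_m$ to $\calB_m$ is compact.

We repeatedly use an elementary fact. If $\re a\ne0$ and $h$ is continuous and periodic, then the equation $w'+aw=h$ has a unique solution with the same period, and
\begin{equation}
\label{ode}
 \max|w|\le\max|h|/|\re a| .
\end{equation}

\begin{lem}
\label{lem:param}
The operator $L^0_cU=(DS-e,\ DZ+\Omega_\ph[Z])$ from $\calB_m^1$ to $\calB_m$ is invertible, and $\|(L_c^0)^{-1}\|\lesssim1/\im u$. The operator $L_c-L_c^0$ is compact.
\end{lem}

{\it Proof}. We have $|\im(\Omega_\psi\overline{\Omega_\ph})|=|\Omega_1|^2|\im\tau|\asymp\im u$. In particular $|\Omega_\ph|\gtrsim\im u$. The harmonic $k\ne0$ of any component solves $\Omega_\ph w_k'+ik\Omega_\psi w_k=h_k$. By (\ref{ode}) and by the equation itself,
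$$
 |k|\max|w_k|\lesssim|\Omega_\ph|\max|h_k|/\im u,\qquad \max|w_k'|\lesssim\max|h_k|/\im u .
$$
For the harmonic $k=0$ of $Z$ we use (\ref{ode}) with $a=1$. For the harmonic $k=0$ of $S$, the number $-e$ is the mean value of $h_0$, and $S_0'=(h_0+e)/\Omega_\ph$. Finally, $L_c-L_c^0$ involves only $Z$ and no derivatives. \qed

\subsection{Central tori}

\begin{lem}
\label{lem:central}
For any $c\in\calG$ the system (\ref{eq}) has a unique solution $U_c\in\calW^1$ with $\|U_c\|_1\le\delta^{11}$. It is holomorphic in $c$ and satisfies $\|U_c\|_1\lesssim\delta^{17}$. The derivative $F_U(c,U_c)$ is a first order differential operator whose coefficients have $\calW$-norms $\lesssim\delta^{15}$.
\end{lem}

{\it Proof}. We expand $F$ in powers of the vector $(Z,\partial Z,\partial S)$, with coefficients in $\calW$. The norm of such a series will mean the sum of the norms of its coefficients, a term of degree $d$ being weighted by $\delta^d$.

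The variables $\kappa_1,\kappa_2$ differ from their values at $c$, which are of order $|u|=\delta/\lambda$, by series of norm $\lesssim\delta$. So $z_j,\overline z_j$ are series of norm $\lesssim\sqrt{|u|}$, and by (i) these norms are less than $\rho/4$. We substitute them into the Taylor series of $H$. The part of $F$ which comes from $\widetilde N+G$ has norm $\lesssim1$. It contains no terms of degree $0$ or $1$, since $G=O_3(Z)$. The part which comes from $R$ has norm $\lesssim\lambda^{24}|u|^{24}=\delta^{24}$.

Thus $F$ is holomorphic for $\|U\|_1<\delta$, in either algebra. For $\|U\|_1\le\delta/2$ we have
$$
 \|F\|\lesssim\delta^{24}+\delta^{-2}\|U\|_1^2,
$$
and the coefficients of $F_U$ have norms $\lesssim\delta^{23}+\delta^{-2}\|U\|_1$.

The operator $L_c$ is diagonal in the Fourier basis. Apart from the term $-e$, its diagonal entries are of the form $i\langle k,\Omega\rangle$, where $k\ne0$ and $|k_3|+\ldots+|k_n|\le1$. By Lemma \ref{lem:div} and (\ref{wedge}), $L_c^{-1}:\calW\to\calW^1$ has norm $\lesssim\delta^{-7}$. So $L_c^{-1}F$ is a contraction of the ball $\|U\|_1\le\delta^{11}$, and its fixed point satisfies the stated estimates. It is holomorphic in $c$ by the implicit function theorem. \qed

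Let $\calS_m$ be the set of solutions $(c,U)\in\calG\times\calB_m^1$ of (\ref{eq}) such that $\|U\|_1<\delta$ and the operator $L_c-F_U$ is Fredholm. By the Lyapunov--Schmidt reduction, $\calS_m$ is a complex space of locally finite dimension. Lemmas \ref{lem:param} and \ref{lem:central} show that $L_c^0-F_U(c,U_c)$ is invertible. Hence $(c,U_c)\in\calS_m$ for all $c\in\calG$ and all $m$.

We will use the following facts about complex spaces \cite{Chi}. The points where the dimension is at least $3$ form an analytic subset. An injective holomorphic map does not decrease the dimension. If a point is isolated in its fiber of a holomorphic map to $\mC^2$, then the dimension at this point is at most $2$. The image of a proper holomorphic map is analytic (Remmert's theorem). A holomorphic function on a compact connected complex space is constant.

\section{Continuation}
\label{sec:cont}

\begin{prop}
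\label{prop:cont}
Suppose $H$ is locally integrable. Then there are $m\ge1$ and $c\in\calG$ with $u=1+i\lambda^7$ such that $\calS_m$ has dimension at least $3$ at the point $(c,U_c)$.
\end{prop}

{\it Proof}. (a) {\it The resonant family near the origin}. Let $\Phi$ and $\widehat N$ be as in Lemma \ref{lem:prelim}. In this part the constants in $O(\cdot)$ may depend on $H$ and $\lambda$.

Take $c\in\calG$ with small $|u|$. On the set $|\im\theta|<1$, $|I-c|<\delta$, $|Z|<\delta$ the map $\Phi$ differs from the identity by $O(|u|^{24})$ in the coordinates $\theta,I,Z$. It preserves the periods of the form (\ref{form}). So it takes the invariant surface $\{I=c,\ Z=0\}$ of $\widehat N$ to a graph which solves (\ref{eq}) with the parameter $c$ and with $\|U\|_1=O(|u|^{24})$. Choose a small $u_0>0$ such that this norm is less than $\delta^{11}$ for $|u|<2u_0$. For these $u$ the graph is $U_c$.

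Let $\beta\notin\mZ$ be a rational number close to $\widetilde b$, and let $m$ be its denominator. We regard $\widehat N$ as a function of $I,\kappa_3,\ldots,\kappa_n$ and put
$$
 \widehat\Delta(I,\kappa_3)=\big(\partial_{\kappa_3}\widehat N-\beta\,\partial_{I_\ph}\widehat N\big)\big|_{\kappa_4=\ldots=\kappa_n=0}.
$$
By (\ref{wedge}),
$$
 \widehat\Delta(c,0)=\Omega_1v+(\widetilde b-\beta)\Omega_\ph+O(|u|^{24}).
$$
Decreasing $u_0$, we make the last term less than $|\Omega_1|\lambda\im u/10$ for $|u|<2u_0$. Then we choose $\beta$ so that
\begin{equation}
\label{beta}
 |(\widetilde b-\beta)\Omega_\ph|<|\Omega_1|\lambda\im u/10\qquad\mbox{on}\quad\calG'=\calG\cap\{|u|>u_0\}.
\end{equation}
By Rouch\'e's theorem, over each $u\in T$ with $u_0<|u|<2u_0$ there is a point $c\in\calG'$ with $\widehat\Delta(c,0)=0$. We call these points {\it initial}.

Let $c$ be initial. Consider the points $(J,\zeta,\zeta^*)\in\mC^2\times\mC\times\mC$ near $(c,0,0)$ such that $\widehat\Delta(J,\zeta\zeta^*)=0$. They form an analytic set of dimension at least $3$. For each of them the graph
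$$
 I=J,\qquad x_3=\zeta e^{i\beta\ph},\quad y_3=\zeta^*e^{-i\beta\ph},\qquad x_j=y_j=0\quad(j\ge4)
$$
over $\mT_m$ is invariant for $\widehat N$ and lies in an energy level. The form (\ref{form}) on it equals $\langle J,d\theta\rangle+\beta\zeta\zeta^*d\ph$ and is closed. The image of this graph under $\Phi$ is therefore a point of $\calS_m$ close to $(c,U_c)$. This point depends on $(J,\zeta,\zeta^*)$ holomorphically and injectively. Hence all initial points belong to the set
$$
 \Gamma_1=\{c\in\calG':\ \dim_{(c,U_c)}\calS_m\ge3\}.
$$
This set is analytic, because $c\mapsto(c,U_c)$ is holomorphic.

(b) {\it Confinement}. The coefficients of the operator $L_c-F_U(c,U_c)$ lie in $\calW$. So it acts on the pairs $(S,Z)$ whose components, together with their first derivatives, lie in $e^{i\beta\ph}\calW$; here we put $e=0$. Let $\Gamma_2$ be the set of $c\in\calG'$ for which it has a nonzero kernel in this space.

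All initial points lie in $\Gamma_2$. Indeed, take $J=c$ and $\zeta^*=0$ in part (a). We obtain solutions $U(\zeta)$ with fixed $c$ and $e$, and
$$
 U(\zeta)(\ph+2\pi,\psi)=U(e^{2\pi i\beta}\zeta)(\ph,\psi).
$$
Their derivative with respect to $\zeta$ at $\zeta=0$ is a nonzero element of the kernel.

Put $\Delta=\mu_3-\beta\Omega_\ph$. By (\ref{wedge}) and (\ref{beta}), $|\Delta|\lesssim\lambda\im u$. Since $\beta\Omega_\ph=\mu_3-\Delta$, the diagonal entries of $L_c$ on our space are of the form $i(\langle k,\Omega\rangle-\Delta)$, where $|k_3|+\ldots+|k_n|\le2$. The vector $k$ vanishes only for the harmonic $e^{i\beta\ph}$ of the component $x_3$. By Lemma \ref{lem:div} all other entries have modulus $\gtrsim|k|\im u$.

So after a change of this single entry $L_c$ has an inverse of norm $\lesssim\delta^{-7}$, whereas $\|F_U\|\lesssim\delta^{15}$. Therefore $L_c-F_U(c,U_c)$ is a holomorphic family of Fredholm operators of index zero, and $\Gamma_2$ is analytic. If $|v|\ge\lambda\im u/2$, then $|\Delta|\gtrsim\lambda\im u\gtrsim\delta^8$ by (\ref{beta}). In this case $\|L_c^{-1}\|\lesssim\delta^{-8}$ and the kernel is trivial. Thus
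\begin{equation}
\label{conf}
 \Gamma_2\subset\{|v|<\lambda\im u/2\}.
\end{equation}

(c) {\it Conclusion}. By (\ref{conf}) the function $u$ maps the analytic set $\Gamma_1\cap\Gamma_2$ properly to the connected domain $T'=T\cap\{|u|>u_0\}$. Its image is an analytic subset of $T'$. By (a) and (b) the image contains an open set, so it is all of $T'$. In particular it contains $1+i\lambda^7$. \qed

\section{The trap}
\label{sec:trap}

\begin{prop}
\label{prop:trap}
Let $m\ge1$, and let $c\in\calG$ be any point with $u=1+i\lambda^7$. Then $U_c$ is an isolated solution of (\ref{eq}) in $\calB_m^1$ for this value of $c$.
\end{prop}

By Proposition \ref{prop:trap}, the dimension of $\calS_m$ at $(c,U_c)$ is at most $2$. In view of Proposition \ref{prop:cont}, $H$ is not locally integrable. So this section completes the proof of Proposition \ref{prop:key}.

\subsection{The region}

At our point $c$ we have $|c-c^*|\lesssim\lambda^7$ and, as $\lambda\to0$,
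\begin{equation}
\label{freq}
 \frac{\Omega_\ph}{\Omega_\psi}=i\gamma\lambda^7(1+o(1)),\qquad
 \frac{\mu_3}{\Omega_\ph}=b+O(\lambda),\qquad
 \frac{\mu_j}{\Omega_\psi}=\gamma_j+o(1)\quad(j\ge4).
\end{equation}
Here $\gamma\ne0$ and $\gamma_j\notin\mZ$ are real constants. The first relation follows from $\Omega_\ph/\Omega_\psi=(q\tau-p)/(a_1+a_2\tau)$, the second from (\ref{wedge}), and the third from Lemma \ref{lem:res}. We put
$$
 s=\lambda^6,\qquad \varsigma=\Omega_\ph/(i\lambda),\qquad\mbox{so that}\quad|\varsigma|\asymp s .
$$

Write $Z=Z^0+Z^1$. The slow part $Z^0$ consists of $[x_3]$ and $[y_3]$, and $Z^1$ contains all other harmonics and components. Let $\calU\subset\calB^1_m$ be the convex open set defined by
\begin{equation}
\label{U}
\begin{array}{c}
 \|[x_3]\|,\ \|[y_3]\|<B|\varsigma|,\qquad \|Z^1\|<s,\qquad \|\partial Z\|<s\lambda^{-2},\\[1mm]
 \|\partial S\|<s^2\lambda^{-2},\qquad |e|<s^2 .
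\end{array}
\end{equation}
By Lemma \ref{lem:central}, $U_c\in\calU$. We also use the weighted norm
$$
 \|U\|_*=s^{-2}(\|\partial S\|+|e|)+s^{-1}(\|Z\|+\|\partial Z\|).
$$

The following estimates hold on the $1$-neighborhood of $\calU$ in this norm. There $\|Z\|\lesssim s$ and $\|P\|\lesssim s^2\lambda^{-2}$. Write $W=G_c+Q$. Apart from $R$, which is $\lesssim s^4$ together with its derivatives, $Q$ consists of terms of the types $P^2$, $PZ^2$, $Z^4$ and their multiples. Hence
$$
 \|Q\|\lesssim s^4\lambda^{-4},\qquad \|Q_Z\|\lesssim s^3\lambda^{-2},\qquad \|Q_I\|\lesssim s^2\lambda^{-2}.
$$
Accordingly $F=F^{\rm cub}+F^{\rm rem}$, where $F^{\rm cub}$ is obtained by putting $G_c$ in place of $W$ in (\ref{eq}). The term $F^{\rm cub}$ is a polynomial in $Z$ and contains no derivatives. We have
\begin{equation}
\label{Fest}
\begin{array}{ll}
 \|F_j^{\rm cub}\|\lesssim s^2,\qquad&\|F_j^{\rm rem}\|\lesssim s^3\lambda^{-4}=s^2\lambda^2,\\[1mm]
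 \|F_0^{\rm cub}\|\lesssim s^3,&\|F_0^{\rm rem}\|\lesssim s^4\lambda^{-4}=s^3\lambda^2,
\end{array}
\end{equation}
and the estimates for $F_j$, $j\ge3$, also hold for $F_j^*$.

\subsection{A priori estimate}

\begin{lem}
\label{lem:apriori}
Any solution $U\in\calU$ of (\ref{eq}) satisfies the non-strict inequalities (\ref{U}) with the right-hand sides halved.
\end{lem}

{\it Proof}. The $k$-th harmonic $w$ of $x_j$ or $y_j$ solves an equation $w'+aw=h/\Omega_\ph$, where $h$ is the $k$-th harmonic of $F_j$ or $F_j^*$ and $a=i(k\Omega_\psi\mp\mu_j)/\Omega_\ph$. By (\ref{freq}), $|\re a|\gtrsim(1+|k|)\lambda^{-7}$ unless $j=3$ and $k=0$. So (\ref{ode}) and (\ref{Fest}) give
\begin{equation}
\label{fast}
 \|Z^1\|+\|\partial_\psi Z\|\lesssim s^2 .
\end{equation}
Now the equations themselves give $\|\partial_\ph Z\|\lesssim s^2\lambda^{-7}=s\lambda^{-1}$; for the slow part we use $|\mu_3|\lesssim\lambda^7$. By Lemma \ref{lem:param}, applied to the last equation (\ref{eq}),
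$$
 \|\partial S\|\lesssim s^3\lambda^{-7}=s^2\lambda^{-1}.
$$
The mean value of the same equation over $\mT_m$ gives $|e|\lesssim s^3$.

It remains to estimate $Z^0$. By (\ref{fast}), replacing $Z$ by $Z^0$ changes $F_3^{\rm cub}$ by $\lesssim s^3$. So by (\ref{mean}) and (\ref{Fest}),
$$
 [F_3]=i\lambda\chi\,([x_3]+[y_3])^2+O(s^2\lambda^2).
$$
The same holds for $-[F_3^*]$. Put $X=[x_3]/\varsigma$, $Y=[y_3]/\varsigma$ and $a=\mu_3/\Omega_\ph$. We average the equations for $x_3,y_3$ over $\psi$ and divide them by $\Omega_\ph\varsigma=i\lambda\varsigma^2$. This gives
$$
 X'=iaX+\chi\,(X+Y)^2+O(\lambda),\qquad Y'=-iaY-\chi\,(X+Y)^2+O(\lambda).
$$
Here $a=b+O(\lambda)$ and $|X|,|Y|<B$. By Lemma \ref{lem:henon}, $|X|,|Y|\le B/2$. \qed

\subsection{Proof of Proposition \ref{prop:trap}}

We rewrite (\ref{eq}) as $U=K(Z)+M(U)$, where
$$
 K(Z)=(L_c^0)^{-1}\big((L_c^0-L_c)U+F^{\rm cub}\big),\qquad M(U)=(L^0_c)^{-1}F^{\rm rem}.
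$$
The map $K$ depends only on $Z$. It is holomorphic, and Lipschitz on bounded sets, with respect to the norm $\|Z\|$ of $\calB_m$.

The operator $L_c^0$ acts on $(S,e)$ and on $Z$ separately. So by Lemma \ref{lem:param} and (\ref{Fest}),
$$
 \|M(U)\|_*\lesssim\lambda^{-7}s^2\lambda^{-4}=\lambda
$$
on the $1$-neighborhood of $\calU$. By the Cauchy estimate, $M$ has Lipschitz constant at most $1/2$ on $\calU$.

Recall that the map $U\mapsto Z\in\calB_m$ is compact. Hence the linearized equation is Fredholm at each point of $\calU$, and the set $\Sigma\subset\calU$ of solutions is a complex space. For $U,U'\in\Sigma$ we have
$$
 \|U-U'\|_*\le2\|K(Z)-K(Z')\|_* .
$$
So every sequence in $\Sigma$ has a subsequence which converges in $\calB^1_m$. By Lemma \ref{lem:apriori} the limit lies in $\calU$, and therefore in $\Sigma$.

Thus $\Sigma$ is compact. Every continuous linear functional on $\calB_m^1$ is constant on each of its connected components. So $\Sigma$ is finite, and $U_c$ is isolated. \qed

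\section{Technical part}
\label{sec:tech}

\subsection{Proof of Lemma \ref{lem:div}}

The functions $f_j$ are real-analytic in $\tau,\sigma$. So there is $C_1\ge1$ such that, at the points under consideration in a fixed neighborhood of the origin, $|f_j|\le C_1$ and $|\im f_j|\le C_1|\im\tau|$. Consider
$$
 \ell=\langle k,\Omega\rangle/\Omega_1=k_1+k_2\tau+\sum_{j\ge3}k_jf_j .
$$
If $|k_1|\ge2C_1(|k_2|+2)$, then $|\ell|\ge|k_1|/2\ge|k|/4$, where $|k|=\sum|k_j|$. If this inequality for $k_1$ fails and $|k_2|\ge4C_1$, then $|\im\ell|\ge|k_2||\im\tau|/2$, and $|k|$ is at most a constant times $|k_2|$. Only finitely many vectors $k\ne0$ remain. For them $\ell\ne0$ at the origin, so $\ell$ is bounded away from zero if $V$ is small. All these estimates survive a small real perturbation of $N$. \qed

\subsection{Proof of Lemma \ref{lem:res}}

Consider an open disk in the real $(\tau,\sigma)$-plane which corresponds to a part of $\calC$ near the origin. We may assume that $\tau\notin\mZ$ and $n!\,\partial_\sigma f_j\notin\mZ$, $j\ge4$, on this disk. For a large prime $q$ the disk contains $n-2$ points $(p/q,(l+t)/q)$, $t=0,\ldots,n-3$, and then $\gcd(p,q)=1$.

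If $n=3$, we are done. Otherwise suppose that at each of these points $qf_j\in\mZ$ for some $j\in\{4,\ldots,n\}$. Then the same $j$ occurs for two values $t<t'$. By the mean value theorem $(t'-t)\,\partial_\sigma f_j\in\mZ$ at an intermediate point. This is a contradiction. \qed

\subsection{Proof of Lemma \ref{lem:henon}}

Let $\chi$ be a Fej\'er kernel, normalized to have integral $1$ over a period. Assume that $\eps\le\min\{1,|b|/2\}$. The functions $\xi=X+Y$ and $\eta=X-Y$ satisfy
\begin{equation}
\label{xieta}
 |\xi'-ia\eta|\le2\eps,\qquad |\eta'-ia\xi-2\chi\xi^2|\le2\eps .
\end{equation}
Put $B_0=1+4/\sin^22\pi b$.

If $|\xi|\le B_0$ on $\mR$, then $|\eta|\le B_1$, where $B_1$ depends only on $b$. Indeed, the first inequality (\ref{xieta}) bounds the mean value of $\eta$ on any interval of length $2\pi$, and the second bounds its variation there. We take $B=B_0+B_1$. It remains to prove that $|X|,|Y|\le B$ implies $|\xi|\le B_0$ if the order of $\chi$ is large and $\eps$ is small.

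Suppose not. Then we have a sequence of counterexamples in which $\eps\to0$ and the order of $\chi$ tends to infinity. After translations by multiples of $2\pi$ we may assume that $|\xi|>B_0$ at some point of $[0,2\pi]$. The functions $\xi$ are uniformly bounded and uniformly Lipschitz. So a subsequence converges locally uniformly to a bounded function, again denoted by $\xi$, with $\sup|\xi|\ge B_0$. By (\ref{xieta}) it satisfies
$$
 \xi''+b^2\xi=2ib\sum_{k\in\mZ}\xi_k^2\,\delta_{2\pi k},\qquad \xi_k=\xi(2\pi k),
$$
in the sense of distributions, where $\delta_{2\pi k}$ are the Dirac measures. Integrating, we obtain the H\'enon recurrence
$$
 \xi_{k+1}+\xi_{k-1}=2\cos(2\pi b)\,\xi_k+2i\sin(2\pi b)\,\xi_k^2 .
$$
Hence $h=\sup|\xi_k|$ satisfies $2|\sin2\pi b|\,h^2\le4h$, that is, $h\le2/|\sin2\pi b|$. For $0\le t\le2\pi$ we have
$$
 \xi(2\pi k+t)=\frac{\xi_k\sin b(2\pi-t)+\xi_{k+1}\sin bt}{\sin2\pi b}.
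$$
So $\sup|\xi|\le4/\sin^22\pi b<B_0$, a contradiction. \qed

\subsection{Proof of Lemma \ref{lem:prelim}}
\label{sec:prelim}

We move the singular point of $H$ to the origin, diagonalize the quadratic part, and perform Birkhoff's normalization in the degrees $3,\ldots,49$. The changes of variables are real affine canonical maps and time-one maps of real polynomial Hamiltonians. They involve finitely many divisors, none of which vanishes at $\omega$. So they depend analytically on the $49$-jet of $H$, and they reduce to the identity for the $49$-jet of $N+G$, which is that of $N$. By (\ref{close}) their composition differs from the identity by $\lesssim\lambda^{24}$ on $D_{\rho/2}$. This proves the first statement.

Now let $H\circ\Phi$ be a function of $\kappa$. The numbers $\pm\Omega_j(0)$ are distinct, so the linear part of $\Phi$ permutes the functions $\kappa_j$ up to signs. Composing $\Phi$ with the inverse of its linear part, we may assume that $\Phi=\id+O_2(\bz)$.

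Suppose $\Phi=\id+O_{d-1}(\bz)$, where $3\le d<50$. Its terms of degree $d-1$ form the Hamiltonian vector field of a homogeneous polynomial $h$ of degree $d$. The terms of degree $d$ in $H\circ\Phi$ show that the Poisson bracket of $h$ with the quadratic part of $H$ is a function of $\kappa$. There are no resonances of order less than $50$, so $h$ itself is a function of $\kappa$. The flow of $h$ preserves $\kappa$. Hence we can replace $\Phi$ by $\Phi\circ\exp(-h)=\id+O_d(\bz)$. Induction on $d$ gives $\Phi=\id+O_{49}(\bz)$. \qed

\section{Plans}

The following questions are not answered here.
\begin{itemize}
\item Two degrees of freedom. Our argument needs two frequencies for the complex torus and a third one for the resonance.
\item Symplectic maps. For a suspension of a map, the tori of Section \ref{sec:tori} have one effective parameter instead of two, and the continuation of Section \ref{sec:cont} is not available.
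\item Divergence of the series $N$ itself on an open dense set. We have proved this only for the normalizing transformation.
\end{itemize}

\end{document}
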